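\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Hyperbolic systems with dispersion and partial damping]{Global existence for nonlinear hyperbolic systems with multiple speeds, dispersion and partial damping}
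\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The subject of this paper is the small data Cauchy problem for symmetric hyperbolic systems in three space dimensions,
\begin{equation}\label{sys}
\sum_{a=0}^3A^a(u)\partial_au+Bu=F(u),\qquad u(0,\cdot)=u_0 .
\end{equation}
The unknown takes values in $\R^d$, and $\partial_0=\partial_t$. The $A^a$ are smooth real symmetric matrices with $A^0(0)=I$, and $F$ is smooth and $O(|u|^2)$. Of the real constant matrix $B$ we ask only that $B_s=\frac12(B+B^T)\ge0$. Its skew part produces dispersion, while $B_s$ damps some, all or none of the waves.

Three mechanisms are known to keep small solutions smooth, and each has its own theory. The first is the null condition of Christodoulou \cite{C} and Klainerman \cite{K2}, without which solutions can blow up \cite{J,Si}. It was extended to several speeds by Yokoyama \cite{Yo}, Sideris and Tu \cite{ST} and Sogge \cite{So}. The second is dispersion, as in the Klein--Gordon equation \cite{K1,Sh}. Here several speeds were treated by Germain \cite{Ge}, Ionescu and Pausader \cite{IP} and Deng \cite{De}, and the two-fluid plasma by Guo, Ionescu and Pausader \cite{GIP}. Katayama \cite{Kat} combined these two mechanisms when there is a single speed. The third is damping, under the condition of Shizuta and Kawashima \cite{SK} that every wave be damped \cite{HN,Y}.

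The systems of continuum physics often mix all three. The scaling vector field used in \cite{ST,So} is then lost, and the Shizuta--Kawashima condition fails. The results we know of without that condition concern particular structures \cite{BZ,BN,MN,QW}. We shall show that in an isotropic medium the three mechanisms are covered by one theorem. Roughly, it says that small solutions are global if every wave either moves or is damped, and if the waves that are neither damped nor dispersed satisfy a null condition.

Let $A(\xi)=\sum_{j=1}^3A^j(0)\xi_j$ and $\cL(\xi)=iA(\xi)+B$, and let $\cL=\cL(D)$, $D=-i\nabla$. Solving \eqref{sys} for $\partial_tu$ gives
\begin{equation}\label{sys2}
\partial_tu+\cL u=\cN(u)=-\sum_{j=1}^3\tilde A^j(u)\partial_ju+\tilde F(u),
\end{equation}
with $\tilde A^j=(A^0)^{-1}A^j-A^j(0)$ and $\tilde F=O(|u|^2)$. Write the quadratic part of $\cN$ as $Q(u,u)$, with $Q$ symmetric, and define its symbol by
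$$Q(e^{ix\cdot\xi}a,e^{ix\cdot\zeta}b)=e^{ix\cdot(\xi+\zeta)}q(\xi,\zeta)[a,b].$$
We assume that the linear part is isotropic: for some orthogonal representation $\pi$ of $SO(3)$ on $\R^d$,
\begin{equation}\label{iso}
\cL(O\xi)=\pi(O)\cL(\xi)\pi(O)^{-1},\qquad O\in SO(3).
\end{equation}
The nonlinear terms need not be isotropic.

For $\rho\in\R$ and $\omega\in S^2$, the eigenvalues of $\cL(\rho\omega)$ that stay on the imaginary axis form distinct analytic branches $i\lambda_k(\rho)$, with orthogonal eigenprojections $\Pi_k(\rho,\omega)$; see Section 2. A constant branch neither moves nor decays, and in applications it is removed by constraints such as Gauss's law. Let $\PP$ be the projection that removes the constant branches. We call $u_0$ \emph{admissible} if the smooth solution satisfies $\PP u=u$ for as long as it exists. If there is no constant branch, all data are admissible. From now on the $\lambda_k$ are the nonconstant branches.

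Our first hypothesis says that every wave moves or is damped.

\smallskip
\noindent{\bf (H1)} For $\rho>0$ in any bounded set, the eigenvalues $\gamma(\rho)+i\lambda(\rho)$ of $\cL(\rho\omega)$ on the range of $\PP$ satisfy
$$|\lambda'(\rho)|+\gamma(\rho)^{1/2}\ge c\rho$$
wherever they are differentiable. For large $\rho$, every $z$ in the range of $\PP(\rho\omega)$ satisfies $|z|\le C(|A(\omega)z|+|B_sz|)$.

\smallskip
The second is the null condition. It concerns only undamped branches that are affine with a common slope.

\smallskip
\noindent{\bf (H2)} If $\lambda_j(\rho)+\lambda_k(\rho')=\lambda_l(\rho+\rho')$ for all $\rho,\rho'$, then
$$\Pi_l(\rho+\rho',\omega)\,q(\rho\omega,\rho'\omega)\bigl[\Pi_j(\rho,\omega)a,\Pi_k(\rho',\omega)b\bigr]\equiv0 .$$

The last concerns zero frequency. Call $\sigma\in\R$ a \emph{threshold} if $\cL(\rho\omega)$ has eigenvalues $i\sigma+O(\rho^2)$ on the range of $\PP$ as $\rho\to0$. Let $\Pi^\sigma(\rho,\omega)$ be their total projection, which has a limit at $\rho=0$. Call $\sigma$ \emph{resonant} if $\lambda_j+\lambda_k\equiv\sigma$ for some $j,k$.

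\smallskip
\noindent{\bf (H3)} If $\sigma$ is a resonant threshold, then $\Pi^\sigma(0,\omega)\,q(\xi,-\xi)=0$ for all $\omega,\xi$.

\smallskip
\noindent In other words, the corresponding components of $Q$ are divergences.

We use only translations and rotations as vector fields. Let $Z=(\partial_1,\partial_2,\partial_3,\Omega_1,\Omega_2,\Omega_3)$, where the $\Omega_j$ generate the action $u\mapsto\pi(O)u(O^{-1}x)$. They differ from the components of $x\wedge\nabla$ by a sign and by constant matrices, and they commute with $\cL$.

\begin{theorem}\label{main}
Assume \eqref{iso} and {\rm(H1)--(H3)}. If $u_0$ is an admissible Schwartz function and
$$\e=\sum_{|\alpha|\le15}\|\la x\ra Z^\alpha u_0\|_2$$
is small enough, then \eqref{sys} has a unique global smooth solution. For $0\le s\le t$ it satisfies
$$\sum_{|\alpha|\le11}\|Z^\alpha u(t)\|_2\le C\e,\qquad
\|u(t)-e^{-(t-s)\cL}u(s)\|_{H^{10}}\le\frac{C\e^2}{\log^{10}(2+s)} .$$
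\end{theorem}

By the last bound, the undamped part of $u$ scatters in $H^{10}$ and the rest tends to zero. Apart from (H2) and (H3), nothing is assumed about resonances. We give three applications, the first to balance laws.

\begin{corr}\label{bal}
Suppose that $\partial_tu+\sum_j\partial_jf^j(u)=g(u)$ takes the form \eqref{sys} after multiplication by $A^0(u)$, that $B=-g'(0)$ is symmetric, that $g$ takes values in the range of $B$, and that \eqref{iso} holds. Let $V_c(\omega)=\ker(A(\omega)-c)\cap\ker B$. If
\begin{equation}\label{lindeg}
\sum_j\omega_jD^2f^j(0)[a,b]\perp V_c(\omega)\qquad\text{for all }a,b\in V_c(\omega),\ c\neq0,
\end{equation}
then the conclusion of Theorem \ref{main} holds.
\end{corr}

The Shizuta--Kawashima condition is that every $V_c$ vanish. Thus it is enough that the moving undamped waves be linearly degenerate at the equilibrium. All data are admissible if $V_0=\{0\}$. We shall deduce that isotropic thermoelasticity with Cattaneo's law has global small solutions with no condition on the quadratic terms. Racke's theorem for Fourier's law \cite{R} does restrict those terms.

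Next, let $c_I>0$ and $m_I\ge0$ be arbitrary, let $b$ be any nonnegative symmetric matrix, and consider, with repeated $K,\mu,\nu$ summed,
\begin{equation}\label{wkg}
(\partial_t^2-c_I^2\Delta+m_I^2)u^I+b^{IK}\partial_tu^K=h^{IK}_{\mu\nu}(U)\partial_\mu\partial_\nu u^K+F^I(U).
\end{equation}
Here $U=(\partial u^J,m_Ju^J)_J$, $h(0)=0$, $F=O(|U|^2)$, and $h^{IK}_{\mu\nu}=h^{IK}_{\nu\mu}=h^{KI}_{\mu\nu}$. Let $C^{IJK}_{\mu\nu\kappa}$ and $B^{IJK}_{\mu\nu}$ be the coefficients of $\partial_\kappa u^J\partial_\mu\partial_\nu u^K$ and $\partial_\mu u^J\partial_\nu u^K$ in the quadratic terms. Let $W_c$ be the space of vectors in $\ker b$ supported on $\{I:c_I=c,\ m_I=0\}$.

\begin{corr}\label{corwkg}
Suppose that
$$C^{IJK}_{\mu\nu\kappa}\xi_\mu\xi_\nu\xi_\kappa\,x^Iy^Jz^K=B^{IJK}_{\mu\nu}\xi_\mu\xi_\nu\,x^Iy^Jz^K=0$$
whenever $x,y,z\in W_c$ and $\xi_0^2=c^2(\xi_1^2+\xi_2^2+\xi_3^2)$. Then \eqref{wkg} has a global smooth solution for all small Schwartz data.
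\end{corr}

For such data, the case $b=0$, $m_I=0$ contains the existence theorem of \cite{So}, and the case $b=0$, $m_I>0$ is the setting of \cite{De}.

Finally, consider a plasma with any number of species, of masses $m_s>0$, charges $q_s\ne0$ and friction coefficients $\nu_s\ge0$:
\begin{equation}\label{em}
\begin{gathered}
\partial_tn_s+\dv(n_sv_s)=0,\\
m_s(\partial_tv_s+v_s\cdot\nabla v_s+\nu_sv_s)+n_s^{-1}\nabla p_s(n_s)=q_s(\mathbf E+v_s\times\mathbf B),\\
\partial_t\mathbf E-c^2\nabla\times\mathbf B=-\textstyle\sum q_sn_sv_s,\qquad\partial_t\mathbf B+\nabla\times\mathbf E=0,\\
\dv\mathbf E=\textstyle\sum q_s(n_s-\bar n_s),\qquad\dv\mathbf B=0 .
\end{gathered}
\end{equation}
The $\bar n_s>0$ are constants, and $c_s^2=p_s'(\bar n_s)/m_s>0$.

\begin{corr}\label{corem}
Suppose that the species with $\nu_s=0$ have distinct sound speeds $c_s$. Then every small Schwartz perturbation of the rest state that satisfies the last line of \eqref{em}, and $m_s\nabla\times v_s+q_s\mathbf B=0$ whenever $\nu_s=0$, gives a global smooth solution.
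\end{corr}

This was proved in \cite{GIP} for two frictionless species in a restricted range of parameters, and in \cite{Du} for one species with friction. Some condition on the sound speeds is needed. Two frictionless species that differ only in the sign of their charge can move together as a neutral gas, and then singularities form \cite{Si}. Unlike these papers, we obtain no useful rate of decay in time. We also do not claim that (H1) and (H3) are necessary.

Our proof keeps two ideas from \cite{So}: to rely on decay like $1/\la x\ra$, and to integrate forcing terms against $1/|x|$. Together with weighted $L^2_tL^2_x$ estimates of the type introduced in \cite{KSS}, they bound any quadratic term on $[T,2T]$ with the loss of a power of $\log T$. Two further steps are needed. First, we derive the weighted estimates for a non-normal symbol from its eigenvalues alone, by a variant of Kato's smoothing argument \cite{Ka2}. Second, on $[T,2T]$ we split $u$ into a smooth free wave, determined at a much earlier time, and a logarithmically small remainder. Terms containing the free wave gain a power of $T$, and the other terms are quadratically small, which beats the loss. Rotations and logarithmic weights were used for Klein--Gordon systems by Deng \cite{De}. Our quasilinear multiplier argument is a matrix version of that of Metcalfe and Sogge \cite{MS}, and Section 3 uses Friedlander's radiation field \cite{F}.

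Section 2 contains the linear estimates and the energy estimates. Section 3 treats interactions with a smooth free wave, and is the only place where (H2) and (H3) are used. The theorem is proved in Section 4 and the corollaries in Section 5.

\section{Background: The symbol, pointwise estimates and $L^2$ estimates}

We begin with the symbol. Write $\cL(\rho e_3)=iH(\rho)+B_s$, with $H$ Hermitian. By Rellich's theorem \cite[II.6.1]{Ka1}, a Hermitian matrix that depends analytically on a real parameter has analytic eigenvalues and eigenprojections. So $H=\sum\lambda_kP_k$ with distinct analytic $\lambda_k$. Apply the theorem again to $P_kB_sP_k+I-P_k$. Let $\Pi_k$ be the eigenprojection of its identically vanishing eigenvalue, and discard $k$ if there is none. Then $B_s\Pi_k=0$ and $\cL\Pi_k=\Pi_k\cL=i\lambda_k\Pi_k$.

The same argument for $H(\rho)/\rho$ shows that $\lambda_k/\rho$ and $\Pi_k$ are analytic in $1/\rho$ for large $\pm\rho$. We extend $\Pi_k$ to all $\omega$ by \eqref{iso}. As a function of $\xi=\rho\omega$, $\rho>0$, it satisfies $|\partial^\beta\Pi_k|\lesssim|\xi|^{-|\beta|}$, and it commutes with $Z$.

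Returning to the convention that $k$ runs over nonconstant branches, put $\Pi_{\rm d}=\PP-\sum\Pi_k$. Let $\gamma_{\rm d}(\rho)$ be the least real part of an eigenvalue of $\cL$ on its range (or $1$, if $\Pi_{\rm d}=0$). An eigenvector with an imaginary eigenvalue lies in $\ker B_s$ and is an eigenvector of $H$. Hence $\gamma_{\rm d}$ has only finitely many zeros.

All these functions of $\rho$, and all eigenvalues of $\cL$, are semialgebraic. They therefore have one-sided Puiseux expansions at every point and at infinity, which may be differentiated, and their real and imaginary parts are piecewise monotone.

If $i\sigma$ is an imaginary eigenvalue of $B$, its eigenvectors are also eigenvectors of $B^*$. So it is semisimple, with an orthogonal eigenprojection $P^\sigma$. By the reduction process \cite[II.2.3]{Ka1}, the nearby eigenvalues of $\cL(\rho\omega)$ split into groups $i\sigma+ic\rho+o(\rho)$, where $c$ is an eigenvalue of $P^\sigma A(\omega)P^\sigma$ on the range of $P^\sigma$. The total projection of each group is analytic in $\rho$, and at $\rho=0$ it is the orthogonal eigenprojection for $c$. The projection $\Pi^\sigma$ is $\PP$ times the one for $c=0$. Thus, for $\rho\le\rho_0$, with $\rho_0\le1$ small,
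\begin{equation}\label{thr}
\Pi^\sigma(\rho,\omega)=\Pi^\sigma(0,\omega)+O(\rho),\qquad(\cL(\rho\omega)-i\sigma)\Pi^\sigma(\rho,\omega)=O(\rho^2).
\end{equation}
We set $\Pi^\sigma=0$ for $\rho>\rho_0$, and $\Pi_{\rm t}=\sum_\sigma\Pi^\sigma$.

For large $\rho$ each eigenvalue is $ic\rho+O(1)$, with $c$ an eigenvalue of $A(\omega)$. If $c\neq0$, then $\lambda'\to c$. If $c=0$, a unit eigenvector $z$ in the range of $\PP$ has $A(\omega)z=O(1/\rho)$, so $\gamma=B_sz\cdot\bar z\gtrsim1$ by (H1). Together with (H1) and the preceding paragraph, this gives
\begin{equation}\label{esc}
|\lambda'|+\gamma^{1/2}\gtrsim
\begin{cases}\min(\rho,1)&\text{on the range of }\PP,\\ 1&\text{on the range of }\PP-\Pi_{\rm t}.\end{cases}
\end{equation}

Consider the following finitely many functions, omitting those that vanish identically:
\begin{equation}\label{list}
\gamma_{\rm d},\qquad\lambda_k'',\qquad\lambda_j'-\lambda_k'\ \ (\lambda_k\text{ affine}),\qquad\sigma-\lambda_j-\lambda_k\ \ (\sigma\text{ a threshold}).
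\end{equation}
Let $\Sigma$ be the finite set consisting of $0$, their zeros and the negatives of their zeros. Put
$$\cG_N=\{\rho\in\R:|\rho|\le N,\ \operatorname{dist}(\rho,\Sigma)\ge1/N\}.$$
There is an $n\ge1$ such that each function in \eqref{list} has absolute value $\gtrsim N^{-n}$ on $\cG_N$, for $N\ge2$.

The next lemma allows us to ignore the eigenvectors of $\cL$.

\begin{lemma}\label{mat}
Let $\cK$ be a matrix of size at most $d$ with $\cK+\cK^*\ge0$ and eigenvalues $\gamma_j+i\lambda_j$, where $\gamma=\min\gamma_j>0$. Let $g\in L^2(\R)$ vanish for $t<0$, and let $\tilde g$ be its Fourier transform. Then
$$\Bigl|\int_0^\infty e^{-t\cK^*}g(t)\,dt\Bigr|^2\le\frac1\pi\int p(\tau)|\tilde g(\tau)|^2d\tau,\qquad p(\tau)=\sum_j\frac{\gamma_j}{\gamma_j^2+(\tau+\lambda_j)^2}.$$
Moreover $\|e^{-t\cK}\|\le2e^{-c\gamma t}$, with $c=c(d)>0$.
\end{lemma}

\begin{proof}
Let $y(t)=\int_t^\infty e^{-(s-t)\cK^*}g(s)\,ds$, so that $-y'+\cK^*y=g$. Then
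$$|y(0)|^2\le2\re\int g\cdot\bar y\,dt=\frac1\pi\re\int(\cK^*-i\tau)^{-1}\tilde g\cdot\overline{\tilde g}\,d\tau .$$
The Hermitian part of $(\cK^*-i\tau)^{-1}$ is nonnegative, so its norm is at most its trace, which is $p(\tau)$. Since $p\le d/\gamma$, duality gives $\int_0^\infty|e^{-t\cK}z|^2dt\le2d|z|^2/\gamma$. The integrand is nonincreasing, so $\|e^{-t\cK}\|\le\frac12$ at $t=8d/\gamma$. The last claim follows.
\end{proof}

In particular,
\begin{equation}\label{damp}
\|e^{-t\cL(\rho\omega)}\Pi_{\rm d}\|\le2\exp(-cN^{-n}t),\qquad\rho\in\cG_N .
\end{equation}

We now fix notation. Let $S(t)=e^{-t\cL}\PP$, and let $(\cdot,\cdot)$ be the $L^2$ inner product. Put
\begin{gather*}
|g|_k=\sum_{|\alpha|\le k}|Z^\alpha g|,\qquad|g|_k^+=|g|_k+|\nabla g|_k,\qquad g^*(r)=\sup_{|x|=r}|g|,\\
\|g\|_{S_r}=\|g(r\,\cdot)\|_{L^2(S^2)},\qquad\|g\|_w=\|\la x\ra^{-1/2}g\|_2,\\
\|g\|_Y=\|g\|_2+\sup_{0<\mu\le1}\mu^{-1/2}\|1_{|D|\le\mu}\Pi_{\rm t}g\|_2,\qquad\|g\|_{Y,k}=\sum_{|\alpha|\le k}\|Z^\alpha g\|_Y .
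\end{gather*}
The operators $S(t)$ are contractions of $L^2$ and of $Y$.

Sobolev's inequality on $\R\times S^2$ gives, as in \cite{So},
\begin{equation}\label{sob}
\la r\ra a^*(r)\lesssim\bigl\||a|_2\bigr\|_{L^2(||x|-r|\le1)} .
\end{equation}
Consequently $\sup_r\la r\ra(a^*)^2+\int\la r\ra(a^*)^2dr\lesssim\||a|_2\|_w^2$. For increasing $\varphi\ge0$ we also have the trace inequality
\begin{equation}\label{tr}
\varphi(r)\|g\|_{S_r}^2\le2\int_r^\infty\|g\|_{S_s}\|\nabla g\|_{S_s}\varphi(s)\,ds .
\end{equation}
With $\varphi=r^2$ it shows that $r\|g\|_{S_r}\lesssim\mu^{1/2}\|g\|_2$ if $\hat g$ is supported in $|\xi|\le\mu$. By duality,
\begin{equation}\label{Y}
\|g\|_Y\lesssim\|g\|_2+\int_0^\infty\|g\|_{S_r}\,r\,dr .
\end{equation}
So if $|g|\le|a||b|$, Schwarz's inequality yields
\begin{equation}\label{prod}
\|g\|_Y\lesssim\bigl(\|a\|_\infty+\|a^*\|_{L^2(dr)}\bigr)\|b\|_2,\qquad\|g\|_Y\lesssim\bigl\||a|_2\bigr\|_w\|b\|_w .
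\end{equation}
Applying \eqref{tr} to $b$ with $\varphi=r^2/\la r\ra$, we also get
\begin{equation}\label{prod2}
\|ab\|_2\lesssim\bigl\||a|_2\bigr\|_w\|b\|_w^{1/2}\|\nabla b\|_w^{1/2}.
\end{equation}

From now on $T$ is large, $\Lambda=\log T$, and $\cI=[T,T']$ with $T'\le2T$. Space-time norms are taken over $\cI\times\R^3$. Set
\begin{gather*}
\|g\|_{LE}^2=\int_\cI\|g\|_w^2\,dt,\\
\|g\|_{*,k}=\sum_{|\alpha|\le k}\bigl(\|Z^\alpha g(T)\|_2+\|Z^\alpha(\partial_t+\cL)g\|_{L^1L^2}\bigr).
\end{gather*}
By Duhamel's formula, any $g=\PP g$ is a superposition of waves $1_{t\ge s}S(t-s)f$, $s\in\cI$. Estimates for such waves therefore extend to $g$, with $\||f|_k\|_2$ replaced by $\|g\|_{*,k}$.

\begin{proposition}\label{le}
If $f=\PP f$, $s\in\cI$ and $g=1_{t\ge s}S(t-s)f$, then
\begin{align}
\|g\|_{LE}&\lesssim\Lambda\|\min(|D|,1)^{-1/2}f\|_2,\label{le1}\\
\|g\|_{LE}&\lesssim\Lambda^2\|f\|_Y,\label{le2}\\
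\|ag\|_{L^1L^2}&\lesssim\Lambda^2\bigl\||a|_2\bigr\|_{LE}\|f\|_2 .\label{le3}
\end{align}
\end{proposition}

\begin{proof}
Let $W(\xi)$ be either of the invariant subspaces in \eqref{esc}, and let $v(\rho)$ be the corresponding lower bound. We claim that
\begin{equation}\label{le0}
\|g\|_{LE}\lesssim\Lambda\|v(|D|)^{-1/2}f\|_2\qquad\text{if }\hat f(\xi)\in W(\xi).
\end{equation}
The region $|x|\ge T$ is handled by $\|g(t)\|_2\le\|f\|_2$. For the rest, apply Lemma \ref{mat} to $\cK=(\cL(\xi)+1/T)|_W$; the added term changes $g$ by a bounded factor. By duality and Plancherel's theorem in $t$, it suffices to show, uniformly in $\tau$, that
\begin{equation}\label{dens}
\int v(|\xi|)\,p(\tau,|\xi|)\,|\hat G(\xi)|^2d\xi\lesssim\Lambda^2\|\la x\ra^{1/2}G\|_2^2
\end{equation}
for $G$ supported in $|x|\le T$.

Consider one term of $vp$. Where $\gamma^{1/2}\gtrsim v$, it is $O(v/(v^2+1/T))$. This is bounded where $v=1$, and has integral $O(\Lambda)$ over the set where $v=\rho<1$. Elsewhere $|\lambda'|\gtrsim v$. Since $\gamma$ is bounded, the term is then at most
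$$C|\lambda'|\min\bigl(T,|\tau+\lambda|^{-1},|\tau+\lambda|^{-2}\bigr),$$
which has integral $O(\Lambda)$ because $\lambda$ is piecewise monotone. So $vp$ is the sum of a bounded function and one with $L^1(d\rho)$ norm $O(\Lambda)$.

Now split $G$ into $O(\Lambda)$ dyadic pieces in $x$, and apply \eqref{tr} with $\varphi=\rho^2$ to their Fourier transforms. This gives $\rho^2\|\hat G\|_{S_\rho}^2\lesssim\Lambda\|\la x\ra^{1/2}G\|_2^2$. Hence \eqref{dens} and \eqref{le0} hold, and so does \eqref{le1}.

For \eqref{le2}, apply the second case of \eqref{le0} to $f-\Pi_{\rm t}f$, and \eqref{le1} to $1_{|D|>1/T}\Pi_{\rm t}f$. For the remaining part use the trivial bound $\|g\|_{LE}\le T^{1/2}\|f\|_2$.

For \eqref{le3}, treat $|\xi|\ge1$ by \eqref{prod} and \eqref{le1}. On each of the $O(\Lambda)$ dyadic shells $1/T\le|\xi|\le1$, \eqref{le1} gives $\|g\|_{LE}\|\nabla g\|_{LE}\lesssim\Lambda^2\|f\|_2^2$. On $|\xi|\le1/T$ the trivial bound gives the same. Now use \eqref{prod2}.
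\end{proof}

We also need a quasilinear estimate with no loss of derivatives. For a given function $u$, let $\cP_u=\sum A^a(u)\partial_a+B$. Then
\begin{multline}\label{en}
\frac d{dt}\re(A^0(u)y,z)+2\re(B_sy,z)\\
=\re\Bigl[(\cP_uy,z)+(y,\cP_uz)+\sum_a\bigl(\partial_a(A^a(u))y,z\bigr)\Bigr],
\end{multline}
and
\begin{equation}\label{Pu}
\cP_u=A^0(u)\Bigl(\partial_t+\cL+\sum\tilde A^j(u)\partial_j\Bigr)+(I-A^0(u))B .
\end{equation}
For a solution $u$ of \eqref{sys}, put
$$E_k(t)^2=\sum_{|\alpha|\le k}\|Z^\alpha u(t)\|_{H^1}^2,\qquad\cE_k=\sup_\cI E_k,\qquad\Theta_k=\bigl\||u|_8|u|_k^+\bigr\|_{L^1L^2}.$$

\begin{proposition}\label{ql}
Let $u=\PP u$ be a solution on $\cI$, Schwartz in $x$, with $|u|_8\lesssim\e_1$ and $\e_1$ small. For $k\le14$,
\begin{gather}
\cE_k^2\le(1+C\e_1)E_k(T)^2+C\cE_k\Theta_k,\label{ql1}\\
\|u\|_{*,k}+\Lambda^{-2}\sum_{|\alpha|\le k}\|\nabla Z^\alpha u\|_{LE}\lesssim\cE_k+\Theta_k .\label{ql2}
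\end{gather}
\end{proposition}

\begin{proof}
Let $g=Z^\alpha u$, $|\alpha|\le k$, and drop the subscripts from $\cE_k,\Theta_k,\cP_u$. In each term of $\partial_aZ^\alpha\cN(u)$, all factors but one carry at most $8$ derivatives. The only terms not controlled by $|u|_k^+$ are $-\tilde A^j(u)\partial_j\partial_ag$, and they cancel in \eqref{Pu}. Eliminating time derivatives by \eqref{sys2}, we obtain
\begin{equation}\label{comm}
|(\partial_t+\cL)g|+|\cP g|+\sum_{a=0}^3|\cP\partial_ag|\lesssim|u|_8|u|_k^+ .
\end{equation}
This bounds $\|u\|_{*,k}$. With $y=z\in\{g,\partial_ag\}$ in \eqref{en}, it gives \eqref{ql1} and
\begin{equation}\label{diss}
\|B_s^{1/2}g\|_{L^2L^2}+\|B_s^{1/2}\partial g\|_{L^2L^2}\lesssim\cE+\Theta .
\end{equation}

Choose smooth radial cutoffs $\chi,\chi_0$, equal to $1$ near infinity and supported where the second part of (H1) holds, with $\chi_0=1$ on the support of $\chi$. Let $g'=\chi(D)g$. By \eqref{le1},
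\begin{equation}\label{low}
\|g'\|_{LE}+\|\nabla(g-g')\|_{LE}\lesssim\Lambda(\cE+\Theta).
\end{equation}
It remains to estimate $\nabla g'$.

For $R\ge1$ let $X=X^l\partial_l$, where $X^l=x_l(R^2+|x|^2)^{-1/2}$ and repeated indices are summed. Let $P_c(\omega)$ be the eigenprojections of $A(\omega)$, let $\tilde P_c=\chi_0(D)P_c(D/|D|)$, and put
$$\cM_0=\sum_c\tilde P_cX\tilde P_c=\chi_0(D)^2X+\cR_0,\qquad\cM=\chi(D)\cM_0\chi(D)=X+\cR .$$
Denote by $\Psi^m$ the operators whose symbols satisfy $|\partial_x^\beta\partial_\xi^{\beta'}a|\lesssim\la x\ra^{-1}\la\xi\ra^{m-|\beta'|}$, uniformly in $R$. All derivatives of $X^l$ are $O(\la x\ra^{-1})$. So the standard calculus \cite[Ch.~18]{H} shows that $\cR_0=\sum\tilde P_c[X,\tilde P_c]\in\Psi^0$, and that $\cR$ is uniformly bounded on $L^2$ and $H^1$.

Apply \eqref{en} with $y=\partial_tg$ and $z=\cM g$. Writing $\dot A^a=A^a(u)-A^a(0)$, we have
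$$\cP z=[\cL,\cM]g+X^l\cP\partial_lg+\dot A^j(\partial_jX^l)\partial_lg+\cR(\partial_t+\cL)g+\dot A^a\partial_a\cR g .$$
Paired with $y$ and integrated in time, every term but the first is $O(\cE\Theta)$. For the last one, move $\dot A^a$ onto $y$. Next,
$$B_s^{1/2}z=\cM B_s^{1/2}g+\chi(D)[B_s^{1/2},\cR_0]g',$$
so the damping term in \eqref{en} is controlled by \eqref{diss} and $\|g'\|_{LE}$. Replacing $y$ by $-\cL g$ costs another $O(\cE\Theta)$. Therefore
$$\Bigl|\int_\cI\re(\cL g',[\cL,\cM_0]g')\,dt\Bigr|\lesssim(\cE+\Theta)^2+\|g'\|_{LE}^2 .$$

Since $A(D)\tilde P_c=c|D|\tilde P_c$ and $[B,\cM_0]=[B,\cR_0]\in\Psi^0$, the operator $\cL^*[\cL,\cM_0]$ has symbol $\chi_0^2A(\xi/|\xi|)^2\,\partial_jX^l\,\xi_j\xi_l$ modulo $\Psi^1$. Thus, with $h=A(D/|D|)g'$,
$$\re(\cL g',[\cL,\cM_0]g')=\int\partial_jX^l\,\partial_jh\cdot\partial_l\bar h\,dx+O\bigl(\|g'\|_w^2+\|g'\|_w\|\nabla g'\|_w\bigr).$$
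The matrix $(\partial_jX^l)$ is positive, and is $\gtrsim1/R$ for $|x|\le R$. Sum over dyadic $R\lesssim T$, and use the energy for $|x|\ge T$. This gives
$$\|\nabla h\|_{LE}^2\lesssim\Lambda\bigl((\cE+\Theta)^2+\|g'\|_{LE}^2+\|g'\|_{LE}\|\nabla g'\|_{LE}\bigr).$$

Finally, by (H1), the matrix $\PP(A(\omega)^2+B_s^2)\PP+I-\PP$ is uniformly invertible on the support of $\chi_0$. Hence $g'=m_1(D)h+m_2(D)B_sg'$ for symbols $m_1,m_2$ of order zero. These are bounded for $\|\cdot\|_w$, so \eqref{diss} gives $\|\nabla g'\|_{LE}\lesssim\|\nabla h\|_{LE}+\cE+\Theta$. Absorbing $\|\nabla g'\|_{LE}$ and using \eqref{low}, we obtain \eqref{ql2}.
\end{proof}

\section{Null form bounds and interactions with a regular wave}

Let $N=T^\eta$, where $\eta>0$ is small and will be fixed in Section 4. The exponents in factors $N^C$ never depend on $\eta$, although implicit constants may. A \emph{regular wave} is a function $\phi$ with
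$$\hat\phi(t,\xi)=\sum_ke^{-it\lambda_k(|\xi|)}\Pi_k(\xi)\hat\psi(\xi),$$
where $\hat\psi$ is supported in $\{|\xi|\in\cG_N\}$ and $|\partial^\beta\hat\psi|\le C_\beta N^{C_\beta}$. If $\phi$ is regular, so is $Z^\alpha\phi$.

Let $\mathfrak N$ be the space of constant coefficient bilinear forms with affine symbols that satisfy the vanishing conditions in (H2) and (H3). It is finite dimensional and invariant under rotations. Hence, for $Q\in\mathfrak N$, $Z^\alpha Q(g,h)$ is a sum of terms $Q'(Z^\beta g,Z^{\beta'}h)$ with $Q'\in\mathfrak N$ and $|\beta|+|\beta'|\le|\alpha|$.

We shall reduce matters to one space dimension by means of
$$g^\sharp(r,\omega)=\frac1{4\pi^2i}\int_\R e^{ir\rho}\hat g(\rho\omega)\rho\,d\rho,\qquad r\in\R,\ \omega\in S^2 .$$
Note that $(\nabla g)^\sharp=\omega\partial_rg^\sharp$ and $\|g^\sharp\|_{L^2(\R\times S^2)}=\sqrt2\|g\|_2$. Inserting $\Pi_k(\rho,\omega)$ or $\Pi_{\rm d}(\rho,\omega)$ in the integral defines $g_k^\sharp$ and $g_{\rm d}^\sharp$.

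\begin{lemma}\label{rad}
For $r>0$, $\ \|rg(r\,\cdot)-g^\sharp(r,\cdot)\|_{L^2(S^2)}\lesssim r^{-1/2}\|(x\wedge\nabla)g\|_2$.
\end{lemma}

\begin{proof}
By orthogonality we may take $\hat g=a(\rho)Y(\omega)$, with $Y$ a spherical harmonic of degree $l$. Let $P_l$ be the Legendre polynomial. The Funk--Hecke formula and an integration by parts give
$$\int_{S^2}e^{i\tau\omega\cdot\theta}Y(\theta)\,d\theta=\frac{2\pi}{i\tau}\Bigl(e^{i\tau}Y(\omega)-e^{-i\tau}Y(-\omega)-Y(\omega)\int_{-1}^1e^{i\tau s}P_l'(s)\,ds\Bigr).$$
In the Fourier inversion formula for $rg$, the first two terms produce $g^\sharp$. The third produces a constant times $Y(\omega)\int_{-1}^1P_l'(s)\check a(rs)\,ds$, where $\check a(y)=\int_0^\infty e^{iy\rho}a(\rho)\rho\,d\rho$. Now use Schwarz's inequality, Plancherel's theorem, and $\int_{-1}^1|P_l'|^2ds=l(l+1)$.
\end{proof}

Let $\mathcal A$ be the set of $k$ for which $\lambda_k(\rho)=m_k+c_k\rho$ is affine with $c_k>0$.

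\begin{lemma}\label{reg}
If $\phi$ is regular, $t\in[T,2T]$ and $x=r\omega$, then
\begin{equation}\label{shell}
\phi=\sum_{k\in\mathcal A}\frac{1_{|r-c_kt|\le T^{1/2}}}{c_kt}\,\phi_k^\sharp+O(N^CT^{-3/2}),\qquad|\phi_k^\sharp|\lesssim\frac{N^C}{\la r-c_kt\ra^2}.
\end{equation}
Moreover,
\begin{equation}\label{phib}
\|\phi\|_\infty+\|\phi^*\|_{L^2(dr)}\lesssim N^CT^{-1},\qquad|\phi|\lesssim N^CT^{-5/4}\la x\ra^{1/4}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{esc}, $|\lambda_k'|\gtrsim1/N$ on $\cG_N$. So if $r\le T/N^2$, two integrations by parts in $\rho$ give $|\phi|\lesssim N^CT^{-2}$. If $r\ge T/N^2$, then Lemma \ref{rad} and Sobolev's inequality on $S^2$ give $\phi=r^{-1}\sum_k\phi_k^\sharp+O(N^CT^{-3/2})$.

If $\lambda_k$ is not affine, then $|\lambda_k''|\gtrsim N^{-n}$ on $\cG_N$, and van der Corput's lemma gives $|\phi_k^\sharp|\lesssim N^CT^{-1/2}$. If $\lambda_k$ is affine with slope $c_k$, two integrations by parts give $|\phi_k^\sharp|\lesssim N^C\la r-c_kt\ra^{-2}$. The part where $|r-c_kt|>T^{1/2}$ then goes into the error, and so does the effect of replacing $r^{-1}$ by $(c_kt)^{-1}$.

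This proves \eqref{shell}, and \eqref{phib} follows. For the part $r\ge T$ of the $L^2(dr)$ norm, use \eqref{sob}.
\end{proof}

Let $\delta=1/(2n+2)$. The following is our null form estimate.

\begin{lemma}\label{tri}
Let $Q\in\mathfrak N$, let $J\subset\cI$ be an interval, and let $u_i=\PP u_i$, $i=1,2,3$. Suppose that one of the $u_i$ is a regular wave. Suppose that each of the other two either has $\|u_i\|_{*,2}\le1$, or solves $\partial_tu_i=\cL^*u_i$ on $J$ with $\||u_i|_2\|_2\le1$. Then
$$\Bigl|\int_J(Q(u_1,u_2),u_3)\,dt\Bigr|\lesssim N^CT^{-\delta}.$$
\end{lemma}

\begin{proof}
Call the regular wave $\phi$ and the other two $g$ and $h$; their positions will not matter. By Duhamel's formula we may shrink $J$ and assume that $g$ and $h$ solve the homogeneous equation or its adjoint. In either case their components on the branch $k$ evolve by $e^{-it\lambda_k}$. Their damped components obey \eqref{damp}, with time measured from one end of $J$.

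Insert \eqref{shell} for $\phi$ and $\nabla\phi$. The error contributes $O(N^CT^{-1/2})$. In the term with $k\in\mathcal A$ we have $r\approx T$. Replace $rg$ and $r\nabla g$ by $g^\sharp$ and $\omega\partial_rg^\sharp$, and do the same for $h$. All of these are $O(1)$ in $L^2(S^2)$ for each $r$, and the differences are $O(T^{-1/2})$ by Lemma \ref{rad}. In view of the decay of $\phi_k^\sharp$, this replacement costs $O(N^CT^{-1/2})$, as does extending the $r$ integral to $\R$. We are left with
\begin{equation}\label{oned}
\int_J\int_{S^2}\int_\R Q_\omega(u_1^\sharp,u_2^\sharp)\cdot\overline{u_3^\sharp}\,dr\,d\omega\,\frac{dt}{c_kt},
\end{equation}
where $\phi^\sharp$ is replaced by $\phi_k^\sharp$, and $Q_\omega$ is $Q$ with $\omega\partial_r$ in place of $\nabla$. Split $g^\sharp$ and $h^\sharp$ into their components.

We claim that if $j={\rm d}$, or if $\lambda_j'\not\equiv c_k$, then
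\begin{equation}\label{line}
\sup_{y\in\R}\int_J\|g_j^\sharp(t,c_kt+y,\cdot)\|_{L^2(S^2)}^2\,dt\lesssim T^{1-2\delta},
\end{equation}
and likewise for $\partial_rg_j^\sharp$ and for $h$. To see this, let $N'=T^{2\delta}$. Since $\int_{\R\setminus\cG_{N'}}\la\rho\ra^{-2}d\rho\lesssim1/N'$, Schwarz's inequality shows that the frequencies outside $\cG_{N'}$ contribute $O(T/N')$. On $\cG_{N'}$ use \eqref{damp} if $j={\rm d}$. Otherwise change variables to $\lambda_j(\rho)-c_k\rho$ on each of the boundedly many intervals of $\cG_{N'}$, and use Plancherel's theorem in $t$. Either way the contribution is $O(N'^{\,n})=O(T^{1-2\delta})$.

By \eqref{line} and the decay of $\phi_k^\sharp$, any term of \eqref{oned} containing such a component is $O(N^CT^{-1}T^{1/2-\delta}T^{1/2})$, as required.

In the remaining terms all three branches are affine with slope $c_k$. If their constant terms are $m_1,m_2,m_3$, the integral over $r$ and $\omega$ equals $e^{-it(m_1+m_2-m_3)}$ times a constant of size $O(N^C)$. If $m_1+m_2=m_3$, this constant vanishes by Plancherel's theorem and (H2). If not, the $t$ integral is $O(N^C/T)$.
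\end{proof}

\begin{corr}\label{duh}
Let $Q\in\mathfrak N$, let $\phi$ be regular, and let $b=\PP b$ with $\|b\|_{*,3}\le1$. If $\eta$ is small, then $\cD(t)=\int_T^tS(t-s)Q(\phi,b)(s)\,ds$ satisfies
$$\sup_\cI\|\cD\|_Y+\|\cD\|_{LE}\lesssim N^CT^{-\delta/16}.$$
\end{corr}

\begin{proof}
By \eqref{prod} and \eqref{phib},
\begin{equation}\label{crude}
\|Q(\phi,b)(t)\|_{Y,2}\lesssim N^C/T .
\end{equation}
Hence $\||\cD|_2\|_2\lesssim N^C$, and Lemma \ref{tri} gives
$$\|\cD(t)\|_2^2=\int_T^t\bigl(Q(\phi,b)(s),S(t-s)^*\cD(t)\bigr)\,ds\lesssim N^CT^{-\delta}.$$
We claim that $\|\cD\|_Y\lesssim N^CT^{-\delta/8}$. The $L^2$ bound takes care of $\mu\ge T^{-\delta/4}$ in the definition of $Y$. So let $|\xi|\le\mu\le T^{-\delta/4}$, and fix a threshold $\sigma$.

Suppose first that $\sigma$ is resonant. Since $q$ is affine, (H3) and \eqref{thr} give
$$|\Pi^\sigma\widehat{Q(\phi,b)}(\xi)|\lesssim|\xi|\bigl(|\widehat{\phi\otimes b}(\xi)|+|\widehat{\nabla\phi\otimes b}(\xi)|\bigr).$$
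By \eqref{phib}, $\mu^{-1/2}\|1_{|D|\le\mu}\Pi^\sigma\cD\|_2\lesssim\mu^{1/2}N^C$.

Now suppose that $\sigma$ is not resonant. We may assume that $b$ is a solution of the homogeneous equation on a subinterval. Write $\Pi^\sigma\hat\cD(\xi)$ as an integral over $s$ and over the frequency $\zeta$ of $\phi$. For small $\eta$ we have $|\xi|\ll N^{-n}$, so $|\xi-\zeta|\in\cG_{2N}$. For the damped part of $b$, the $s$ integral is then $O(N^C)$ by \eqref{damp}. For the branches $j$ of $\phi$ and $k$ of $b$, it is
$$\int e^{-(t-s)\cL(\xi)}\Pi^\sigma e^{-is\theta}\,ds,\qquad\theta=\lambda_j(|\zeta|)+\lambda_k(|\xi-\zeta|).$$
Here $|\sigma-\theta|\gtrsim N^{-n}$, by \eqref{list} and because $\lambda_k$ is Lipschitz. By \eqref{thr}, $\cL(\xi)-i\theta$ has an inverse of size $O(N^n)$ on the range of $\Pi^\sigma$, so this integral is $O(N^n)$. Schwarz's inequality in $\zeta$ gives $|\Pi^\sigma\hat\cD(\xi)|\lesssim N^C$. Hence $\mu^{-1/2}\|1_{|D|\le\mu}\Pi^\sigma\cD\|_2\lesssim\mu N^C$, and the claim is proved.

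Finally, cut $\cI$ into about $T^{\delta/8}$ equal intervals. On each of them, \eqref{le2}, \eqref{crude} and the claim bound the $LE$ norm of $\cD$ by $\Lambda^2N^CT^{-\delta/8}$. Summing the squares finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}

We use the standard local theory for symmetric hyperbolic systems \cite[Ch.~2]{Ma}. Small Schwartz data give a unique smooth local solution, which continues as long as $\|u\|_{W^{1,\infty}}$ stays small. Weighted energy estimates show that it remains a Schwartz function of $x$.

Let $\e_1=C_0\e$, where $C_0$ is to be chosen, and assume that for $0\le s\le t\le T'$,
\begin{gather}
E_{14}(t)\le\e_1\la t\ra^\eta,\qquad E_{11}(t)\le\e_1,\label{b1}\\
\|u(t)-S(t-s)u(s)\|_{Y,10}\le\e_1\log^{-10}(2+s).\label{b2}
\end{gather}
We shall find $\eta$, $T_*$ and $C$, independent of $C_0$, with the following property. If $\e_1$ is small and $T_*\le T\le t\le T'\le2T$, then

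\smallskip
{\bf i)} $E_{14}(t)\le(1+C\e_1)E_{14}(T)$;

{\bf ii)} $\|u(t)-S(t-T)u(T)\|_{Y,10}\le C\e_1^2\Lambda^{-11}$;

{\bf iii)} $E_{11}(t)^2\le E_{11}(T)^2+C\e_1^3\Lambda^{-6}$.
\smallskip

This will prove the theorem. Indeed, on $[0,T_*]$ the energy estimate and \eqref{prod} give $E_{14}\le C_*\e$ and $\|\cN(u)\|_{Y,10}\le C_*\e^2$, if $\e$ is small. Iterate i)--iii) over dyadic intervals, recalling that $S$ is a contraction of $Y$. We get
$$E_{14}(t)\le2C_*\e\la t\ra^{C\e_1},\qquad E_{11}(t)^2\le C_*^2\e^2+C\e_1^3,$$
and \eqref{b2} with $C\e_1^2$ in place of $\e_1$. If $C_0=8C_*$ and $\e$ is small, these bounds improve \eqref{b1} and \eqref{b2} by a factor of two. By continuity the solution is global and satisfies the stated estimates.

\medskip
\noindent{\bf The splitting.}
By \eqref{sob} and \eqref{b1}, $\la x\ra|u|_8\lesssim\e_1$. For $g=Z^\alpha u$, $|\alpha|\le14$, the weighted energy inequality and \eqref{comm} give
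$$\frac d{dt}\|\la x\ra g\|_2\le C\|g\|_2+\|\la x\ra(\partial_t+\cL)g\|_2\lesssim E_{14}.$$
Hence $\|\la x\ra|u(t)|_{14}\|_2\lesssim\e_1\la t\ra^2$.

Let $T_0=N^{1/16}$ and $f=\chi(x/N)u(T_0)$, where now $\chi\in C_0^\infty$ is radial and equals $1$ near $0$. By \eqref{Y}, $\|h\|_Y\lesssim\|\la x\ra^{3/4}h\|_2$. Therefore $\|u(T_0)-f\|_{Y,12}\lesssim\e_1T_0^2N^{-1/4}$.

Let $\beta$ be a smooth even cutoff, supported in $\cG_N$ and equal to $1$ on $\cG_{N/2}$, with $|\beta^{(j)}|\lesssim N^j$. By \eqref{tr} with $\varphi=\rho^2$ and $\varphi=\rho$, and Hardy's inequality,
$$\rho^2\|\hat h\|_{S_\rho}^2\lesssim\min(\rho,1)\|\la x\ra h\|_2^2 .$$
Use this for $h=Z^\alpha f$ within $2/N$ of $\Sigma$, and use one extra derivative for $\rho\ge N/2$. This gives $\|f-\beta(|D|)f\|_{Y,12}\lesssim\e_1T_0^2N^{-1/2}$.

Now put
$$\phi(t)=\sum_k\Pi_kS(t-T_0)\beta(|D|)f,\qquad v=u-\phi .$$
Both functions are real. Since $f$ is supported in $|x|\lesssim N$, $\phi/\e_1$ is a regular wave. For $t\ge T$ and small $\eta$, the damped part of $S(t-T_0)\beta(|D|)f$ is exponentially small by \eqref{damp}. So
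$$\|S(t-T_0)u(T_0)-\phi(t)\|_{Y,12}\lesssim\e_1N^{-1/8}.$$
By \eqref{b1} and \eqref{b2}, on $\cI$ we have
\begin{equation}\label{s1}
\bigl\||\phi|_{11}^+\bigr\|_2\lesssim\e_1,\qquad\|v\|_{Y,10}\lesssim\e_1\Lambda^{-10}.
\end{equation}
Fix $c_0>0$ smaller than every $c_k/2$, $k\in\mathcal A$. Using \eqref{shell} for $|x|\le c_0T$ and \eqref{sob} elsewhere, we get, with no loss of a power of $N$,
\begin{equation}\label{s2}
|\phi|_8\lesssim\e_1/T,\qquad\la x\ra(|\phi|_8+|v|_8)\lesssim\e_1 .
\end{equation}

The remainder solves
$$(\partial_t+\cL)v=\cN(u)=\cN(v)+G,\qquad G=Q(\phi,2u-\phi)+G_3 .$$
Here $G_3$ is at least cubic, and each of its terms contains a factor $\phi$ or $\nabla\phi$. By Leibniz's rule,
$$|G|_{12}\lesssim|\phi|_{13}(|u|_{13}+|\phi|_{13}),$$
and $|G_3|_{12}$ satisfies the same bound with an extra factor $|u|_8+|\phi|_8\lesssim\e_1/\la x\ra$. So \eqref{phib}, \eqref{prod} and \eqref{b1} give
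\begin{equation}\label{cub}
\|G_3\|_{Y,12}+\bigl\||v||G|_{12}\bigr\|_2\lesssim\e_1^3N^CT^{-5/4},\qquad|G|\lesssim\e_1^2N^CT^{-5/4}.
\end{equation}
We now fix $\eta$ so small that all the requirements above hold, and so that the finitely many quantities $N^CT^{-\delta/16}$ below are at most $T^{-\delta/32}$.

\medskip
\noindent{\bf Proof of i) and ii).}
Let $\ell=\||v|_{10}\|_{LE}$. We assume that
\begin{equation}\label{inner}
\ell\le\e_1\Lambda^{-6},
\end{equation}
and show that $\ell\lesssim\e_1\Lambda^{-8}$. Since $\ell$ is continuous in $T'$ and vanishes when $T'=T$, this proves \eqref{inner} if $T_*$ is large.

Let $k=11$ or $14$. In $\Theta_k$ write $|u|_8\le|\phi|_8+|v|_8$. Estimate the first part by \eqref{s2}. In the second, use \eqref{le3} for $Z^\alpha u$ and \eqref{prod} for $\nabla Z^\alpha u$. By \eqref{ql2},
$$\Theta_k\lesssim\e_1\cE_k+\Lambda^2\ell\,(\cE_k+\Theta_k).$$
Hence $\Theta_k\lesssim\e_1\cE_k$, and i) follows from \eqref{ql1}. Using \eqref{ql2} again, together with \eqref{le1} and \eqref{s1} for $\phi$, we also obtain
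\begin{gather}
\|u\|_{*,14}+\|v\|_{*,14}\lesssim\e_1N^C,\label{s3}\\
\|v\|_{*,11}+\Lambda^{-2}\sum_{|\alpha|\le11}\|\nabla Z^\alpha v\|_{LE}\lesssim\e_1 .\label{s4}
\end{gather}

Let $\cD=\int_T^tS(t-s)G\,ds$. By Corollary \ref{duh}, \eqref{s3}, \eqref{cub} and \eqref{le2},
\begin{equation}\label{s5}
\sup_\cI\|\cD\|_{Y,10}+\bigl\||\cD|_{10}\bigr\|_{LE}\lesssim\e_1^2T^{-\delta/32}.
\end{equation}
Integration by parts gives $\|\nabla g\|_w^2\lesssim\|g\|_w(\|g\|_w+\|\nabla^2g\|_w)$. With \eqref{s4} this yields $\||v|_{10}^+\|_{LE}\lesssim\ell+(\e_1\Lambda^2\ell)^{1/2}$. Since $|\cN(v)|_{10}\lesssim|v|_8|v|_{10}^+$, it follows from \eqref{prod} that
\begin{equation}\label{s6}
\int_\cI\|\cN(v)\|_{Y,10}\,dt\lesssim\ell\bigl(\ell+(\e_1\Lambda^2\ell)^{1/2}\bigr).
\end{equation}
By \eqref{inner}, the right side is $O(\e_1\Lambda^{-2}\ell)$. Now apply \eqref{le2} to Duhamel's formula for $v$, and use \eqref{s1} and \eqref{s5}:
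$$\ell\lesssim\e_1\Lambda^{-8}+\e_1\ell+\e_1^2T^{-\delta/32}.$$
So $\ell\lesssim\e_1\Lambda^{-8}$, as claimed. The right side of \eqref{s6} is then $O(\e_1^2\Lambda^{-11})$. Since
$$u(t)-S(t-T)u(T)=\int_T^tS(t-s)\cN(v)\,ds+\cD(t),$$
this and \eqref{s5} prove ii).

\medskip
\noindent{\bf Proof of iii).}
Let $\Gamma$ be $Z^\alpha$ or $\partial_jZ^\alpha$, with $|\alpha|\le11$. We estimate the change in each term of
$$\|\Gamma u\|_2^2=\|\Gamma\phi\|_2^2+2(\Gamma v,\Gamma\phi)+\|\Gamma v\|_2^2 .$$
The first is constant. Since $B_s\Gamma\phi=0$, the derivative of $(\Gamma v,\Gamma\phi)$ is $(\Gamma\cN(u),\Gamma\phi)$. The time integral of its quadratic part is $O(\e_1^3T^{-\delta/32})$, by Lemma \ref{tri} and \eqref{s3}. The higher order part is bounded by
$$\int|\phi|_{12}|u|_8^2|u|_{13}\,dx\lesssim\e_1^4N^CT^{-5/4},$$
where we used \eqref{phib}.

For the third term, use \eqref{en} for $\cP_v$, with $y=z=\Gamma v$, and discard the nonnegative damping term. As in \eqref{comm},
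$$\cP_v\Gamma v=A^0(v)\Gamma G+O(|v|_8|v|_{11}^+),\qquad|\partial v|\lesssim|v|_1+|G| .$$
By \eqref{le3}, \eqref{prod} and \eqref{s4},
$$\bigl\||v|_8|v|_{11}^+\bigr\|_{L^1L^2}\lesssim\e_1\Lambda^2\ell\lesssim\e_1^2\Lambda^{-6}.$$
The terms involving $(A^0(v)-I)\Gamma G$, $\Gamma G_3$ and $|G||\Gamma v|^2$ are controlled by \eqref{cub}. The remaining one is
$$\int_T^t\bigl(\Gamma Q(\phi,2u-\phi),\Gamma v\bigr)\,ds,$$
which is $O(\e_1^3T^{-\delta/32})$ by Lemma \ref{tri} and \eqref{s3}. Finally, $A^0(v)=I+O(\e_1\Lambda^{-10})$ at both endpoints, by \eqref{s1}. Summing over $\Gamma$ gives iii), and the theorem is proved. \qed

\section{Proof of the corollaries}

\noindent{\bf Proof of Corollary \ref{bal}.}
Since $B$ is symmetric, the undamped branches are $\lambda=c\rho$, with eigenspaces $V_c(\omega)$, and $\PP$ is the projection onto $V_0^\perp$. This gives the second part of (H1). The orthogonal complement of $\bigoplus_cV_c$ is invariant under $A(\omega)$ and $B$, and in it no eigenvector of $A(\omega)$ lies in $\ker B$. By the theorem of Shizuta and Kawashima \cite{SK}, this implies $\gamma\gtrsim\rho^2/(1+\rho^2)$ there. So (H1) holds.

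The projection of $\cN(u)$ onto $\ker B$ is a divergence, and $0$ is the only possible threshold. Hence (H3) holds, and (H2) reduces to \eqref{lindeg}. \qed

\medskip
As an example, take thermoelasticity with Cattaneo's law, for the displacement gradient $G$, velocity $v$, entropy $s$ and thermal impulse $w$:
\begin{gather*}
\partial_tG=\nabla v,\qquad\partial_tv=\dv e_G,\qquad\partial_tw+\nabla\theta=-\theta e_w/\kappa,\\
\partial_t\bigl(e+\tfrac12|v|^2\bigr)=\dv(v\cdot e_G-\theta e_w).
\end{gather*}
Here $\kappa>0$, the internal energy $e(G,s,w)$ is invariant under $O(3)$, and $\theta=e_s>0$. At the stress-free rest state we assume that $e_{Gs}=\beta I$ with $\beta\ne0$, and that the Hessian of $e$ is positive definite. For a stable frame indifferent material, the latter is arranged by adding a small multiple of the null Lagrangian $(\operatorname{tr}G)^2-\operatorname{tr}G^2$.

Smooth solutions satisfy $\partial_ts+\dv e_w=|e_w|^2/\kappa$, and $-s$ is a strictly convex function of the conserved variables. Its Hessian is therefore a symmetrizer. After a linear normalization, $B$ is a positive multiple of the orthogonal projection onto $w$.

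The space $V_0(\omega)$ is the orthogonal complement of $\{G=a\otimes\omega\}$, so data with curl-free $G$ are admissible. For a vector in $V_c(\omega)$, $c\neq0$, we have $w=0$ and $G=-c^{-1}v\otimes\omega$. The linearized equations for $s$ and $w$ then force the perturbations of $s$ and $\theta$ to vanish, whence $\beta\,v\cdot\omega=0$. So only shear waves are undamped. The half turn about $\omega$ acts on them as $-1$, and it preserves the trilinear form in \eqref{lindeg}. That form therefore vanishes, and Corollary \ref{bal} applies to every such $e$.

\medskip
For the other two corollaries we need two observations. First, suppose that linear constraints define a space $V(\xi)$ containing the range of $\cL(\xi)$, on which $\cL$ has no constant imaginary branch. Then $V^\perp\subset\ker\cL^*=\ker\cL$, so $V$ is the range of $\PP$. The second is the following.

\begin{lemma}\label{pencil}
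Let $\mathsf C>0$, $\mathsf M\ge0$ and $b\ge0$ be real symmetric matrices. Then the roots $\mu=\gamma+i\lambda$ of $\det(\mu^2-\mu b+\rho^2\mathsf C+\mathsf M)=0$ satisfy the first part of {\rm(H1)}.
\end{lemma}

\begin{proof}
By compactness it suffices to consider a Puiseux branch with $\mu\to i\lambda_0$ as $\rho\to\rho_1\ge0$. Let $y$ be a unit null vector of the matrix, and let $y_0$ be a limit point of $y$.

Suppose that $by_0=0$, which is automatic if $\lambda_0\ne0$. Then $(\rho_1^2\mathsf C+\mathsf M)y_0=\lambda_0^2y_0$. Pairing the equation for $y$ with $y_0$ gives
$$\frac{\mu^2+\lambda_0^2}{\rho^2-\rho_1^2}\to-\mathsf Cy_0\cdot\bar y_0<0 .$$
So $|\lambda'|\gtrsim\rho$ if $\lambda_0\neq0$. If $\lambda_0=0$, then $\rho_1=0$ and $|\lambda'|\gtrsim1$.

If $by_0\neq0$, then $\lambda_0=\rho_1=0$. Pairing with $y$ gives $\mu^2-\mu b_1+b_2=0$, with $b_1\approx1$ and $b_2\gtrsim\rho^2$. The small root is real and $\gtrsim\rho^2$.
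\end{proof}

\noindent{\bf Proof of Corollary \ref{corwkg}.}
Let $\mathsf C=\operatorname{diag}(c_I^2)$, $m=\operatorname{diag}(m_I)$ and $g_{jk}=\mathsf C\delta_{jk}+h_{jk}$. The unknowns $p=\partial_tu$, $r_j=\partial_ju$, $z=mu$ satisfy the symmetric system
\begin{gather*}
(1-h_{00})\partial_tp-2h_{0j}\partial_jp-g_{jk}\partial_jr_k+bp+mz=F,\\
g_{jk}(\partial_tr_k-\partial_kp)=0,\qquad\partial_tz-mp=0 .
\end{gather*}
After rescaling $r$, this has the form \eqref{sys}, and $Q$ has only a $p$ component. The constraints $\nabla\times r=0$ and $\nabla z=mr$ propagate.

On the constraint space the eigenvalues are those of Lemma \ref{pencil}, with $\mathsf M=m^2$. There, for large $\rho$, $A(\omega)$ controls $p$ and $r$, and $z=O(|r|/\rho)$. So (H1) holds.

The undamped branches are of the form $\pm(c_I^2\rho^2+m_I^2)^{1/2}$ with $m_I>0$, or $\pm c\rho$ with polarization in $W_c$. Thus (H2) follows from the assumed null condition. Each branch is a multiple of $\rho$ plus $O(1/\rho)$ at infinity, so no threshold $\sigma\ne0$ is resonant.

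Finally, a vector in the range of $\Pi^0(0,\omega)$ is annihilated by $P^0A(\omega)$. All $r$ directions lie in $\ker B$, so such a vector has $p=0$. As $\Pi^0(0,\omega)$ is an orthogonal projection, it annihilates $Q$. This gives (H3). \qed

\medskip
\noindent{\bf Proof of Corollary \ref{corem}.}
Multiply the evolution equations for $n_s,v_s,\mathbf E,\mathbf B$ by $p_s'/n_s$, $n_s$, $1$, $c^2$, respectively, and rescale the perturbations. This gives \eqref{sys} with \eqref{iso}. The constraints are linear, and they propagate, because $\varOmega=m_s\nabla\times v_s+q_s\mathbf B$ satisfies $\partial_t\varOmega=\nabla\times(v_s\times\varOmega)$ when $\nu_s=0$.

The matrix $A(\omega)$ controls the densities, the longitudinal velocities and the transverse fields. For large $\rho$, the other components are controlled by friction or are $O(1/\rho)$ by the constraints. This is the second part of (H1).

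Let $\varpi_s=q_s(\bar n_s/m_s)^{1/2}$, $\mathsf C=\operatorname{diag}(c_s^2)$ and $\nu=\operatorname{diag}(\nu_s)$. On the constraint space, a longitudinal mode $e^{-\mu t}$, with $y_s=(m_s/\bar n_s)^{1/2}(n_s-\bar n_s)$, satisfies
\begin{equation}\label{long}
(\mu^2-\mu\nu+\rho^2\mathsf C+\varpi\varpi^T)y=0 .
\end{equation}
Lemma \ref{pencil} applies to these modes. For a transverse mode, either $\mu$ is one of the positive $\nu_s$, or
\begin{equation}\label{trans}
\mu^2+c^2\rho^2+\sum_{\nu_s=0}\varpi_s^2+\sum_{\nu_s>0}\frac{\varpi_s^2\mu}{\mu-\nu_s}=0 .
\end{equation}

Suppose first that some $\nu_s$ is positive. Taking imaginary parts shows that \eqref{trans} can have an imaginary root only when $\mu=\rho=0$ and every $\nu_s$ is positive. In that case the nearby root is real and comparable to $\rho^2$. So (H1) holds. An imaginary root of \eqref{long} with $\rho\neq0$ would have $\nu y=0$. A row with $\nu_s>0$ then gives $\varpi\cdot y=0$, so $y$ is an eigenvector of $\mathsf C$. It is therefore supported on a single frictionless species, which contradicts $\varpi\cdot y=0$. Thus there are no branches $\lambda_k$, and (H2) and (H3) are vacuous.

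If every $\nu_s=0$, the transverse branches are $\pm(c^2\rho^2+|\varpi|^2)^{1/2}$, and (H1) holds again. The longitudinal branches are $\pm c_s\rho+O(1/\rho)$ at infinity. None of them is affine, because
$$\det\bigl(\rho^2(\mathsf C-c_s^2)+\varpi\varpi^T\bigr)=\varpi_s^2\prod_{r\ne s}\rho^2(c_r^2-c_s^2)\neq0 .$$
So (H2) is vacuous. Since $\lambda^2\gtrsim\rho^2$, zero is not a threshold, and the behavior at infinity shows that no other threshold is resonant. Hence (H3) is vacuous too. \qed

\end{document}
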